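# On sharp $L^p$ bounds for maximal operators along curves of finite type in $\mathbb R^n$ with arbitrary dilation sets

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine, up to the endpoint, the range of $L^p$ boundedness of the maximal operator along a curve of finite type in $\mathbb R^n$, $n\ge2$, with dilations restricted to an arbitrary set $E\subset(0,\infty)$. The critical exponent is $\max\{1+\beta,d\beta\}$. Here $\beta$ is the dilation invariant Minkowski dimension of $E$, and $d$ is the largest order of contact of the curve with a hyperplane missing the origin. For nondegenerate curves $d=n$.

## 1. Introduction

The $L^p$ range of a maximal average depends on the curvature of the submanifold and on the size of the set of dilations. For spheres, the second dependence has been understood for thirty years. For curves in higher dimensions the sharp range was found only recently, and with all dilations allowed.

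Let $n\ge2$, and let $\gamma$ be a smooth curve in $\mathbb R^n$ defined near $[0,1]$. It is *nondegenerate* if $\gamma'(s),\dots,\gamma^{(n)}(s)$ span $\mathbb R^n$ for every $s\in[0,1]$. It is of *finite type* if the vectors $\gamma^{(j)}(s)$, $j\ge1$, span $\mathbb R^n$ for every such $s$. For nonempty $E\subset(0,\infty)$ and continuous $f$, put
$$\mathcal M^E_\gamma f(x)=\sup_{t\in E}\int_0^1|f(x-t\gamma(s))|\,ds .$$
Let $N(E,\delta)$ be the least number of intervals of length $\delta$ covering $E$, and define
$$E_k=2^{-k}E\cap[1,2],\qquad \beta(E)=\limsup_{\delta\to0}\frac{\log\sup_{k\in\mathbb Z}N(E_k,\delta)}{\log(1/\delta)}\in[0,1].$$
We sort the earlier results by dilation set, writing $\beta=\beta(E)$.

**Case(1)** $E=\{2^k:k\in\mathbb Z\}$. The operator is bounded for all $p>1$, by Duoandikoetxea–Rubio de Francia [5].

**Case(2)** $E=(0,\infty)$. For nondegenerate curves the sharp range is $p>n$. This is due to Bourgain [2] for $n=2$. For $n=3$ it is due to Ko–Lee–Oh [12] and Beltran–Guo–Hickman–Seeger [1], after Pramanik–Seeger [17], and for $n=4$ to Gan–Maldague–Oh [7]. After progress in [13, 7, 16], Gan–Oh–Shin [8] proved it in all dimensions. Plane curves of finite type were treated by Iosevich [11].

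**Case(3)** $E\subset(0,\infty)$ and $\gamma$ is a circle. Seeger–Wainger–Wright [19] showed that the critical exponent is $1+\beta$.

**Case(4)** $E\subset[1,2]$ and $\gamma$ is a plane curve of finite type. Li–Wang [14] obtained $L^p\to L^q$ estimates. They pointed out that the problem for general $E\subset(0,\infty)$ was open.

**Case(5)** $E\subset(0,\infty)$, $n\ge3$ and $\gamma$ is nondegenerate. A single average gains any number of derivatives below $\min\{\frac1r,\frac1n(\frac12+\frac1r)\}$ on $L^p$, where $r=\max\{p,p'\}$; see [13, 7]. Covering $E$ then gives boundedness when this number exceeds $\beta/p$.

To our knowledge, the critical exponent in Case(5) was not known in any dimension $n\ge3$. Helical maximal functions are among the further directions in the survey [18] on restricted dilation sets. Our first theorem finds this exponent.

**Theorem 1.1.** *Let $\gamma$ be nondegenerate, let $E\subset(0,\infty)$, and put $\beta=\beta(E)$. Then $\mathcal M_\gamma^E$ is bounded on $L^p(\mathbb R^n)$ if*
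$$p>\max\{1+\beta,\;n\beta\},$$
*and it is unbounded if $1\le p<\max\{1+\beta,n\beta\}$.*

**Remark 1.2.** For $n\ge 3$, the argument in Case(5) reaches this exponent only when $\beta\le\frac1{2n-3}$ or $\beta=\frac2n$. For example, $E=\{2^k(1+1/j):k\in\mathbb Z,\ j\ge1\}$ has $\beta=1/2$. That argument gives $p>5/3$ for $n=3$ and $p>n-2$ for $n\ge5$, while Theorem 1.1 gives $p>3/2$ and $p>n/2$. The case $\beta=1$ is the theorem of [8]. We include it because we need the dependence of the norm on the position of the curve. We make no claim at the critical exponent.

The proof starts from an idea of Li–Wang [14]. Each piece of the operator is essentially constant in $t$ at a scale of its own, and $E$ should be covered at that scale. In [14] this measures the cost of moving a rescaled arc far from the origin, and it also cancels a loss caused by small curvature. We apply the idea to the frequency pieces of a sum of planks. Decoupling is less efficient on a piece of lower frequency, but fewer intervals are needed to cover $E$, and the two effects balance.

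Our multiscale planks are related to those of [13, 6, 7]. Lemma 2.2 below is a weighted form of the refined decoupling of Guth–Iosevich–Ou–Wang [10]; see [4] for another weighted form. The combination of refined decoupling with a Kakeya-type estimate for planks is due to Gan–Oh–Shin [8], who use induction on an integer exponent. Our exponents are not integers. We instead bound the best constant in the plank inequality by a fractional power of itself, at the same exponent. The range $p<2$ needs a separate argument for the adjoint operator, in which the dimension of $E$ appears as a Frostman condition.

Now let $\gamma$ be of finite type. Let $d(\gamma)$ be the largest order to which a function $s\mapsto\xi\cdot\gamma(s)-1$, with $\xi\in\mathbb R^n$, vanishes at a point of $[0,1]$. By compactness $d(\gamma)<\infty$. We show in Section 4 that $d(\gamma)\ge n$, with equality for nondegenerate curves.

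**Theorem 1.3.** *Let $\gamma$ be of finite type, let $E\subset(0,\infty)$, and put $\beta=\beta(E)$, $d=d(\gamma)$. Then $\mathcal M^E_\gamma$ is bounded on $L^p(\mathbb R^n)$ if $p>\max\{1+\beta,d\beta\}$, and it is unbounded if $1\le p<\max\{1+\beta,d\beta\}$.*

For $n=2$ this settles, up to the endpoint, the problem for curves mentioned in Case(4).

**Conventions:** The constant in $X\lesssim Y$ may depend on $n$, the exponents, fixed cutoffs, the constants $C_e,C_k,C_E$, and an integer $M$, all introduced below. It never depends on $K,\rho,H,\lambda,V$ or the functions. We write $X\lessapprox Y$ if $X\lesssim K^CY$, where $C$ depends only on $n$ and the exponents. In particular, $C$ is independent of $M$.

## 2. Preliminaries

We first introduce the planks. Let $e:[0,1]\to\mathbb R^n$ be smooth, with $\|e\|_{C^n}\le C_e$ and $|\det(e,e',\dots,e^{(n-1)})|\ge C_e^{-1}$. For $0<r\le1$ put
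$$L_{s,r}\xi=\big(r^je^{(j)}(s)\cdot\xi\big)_{j=0}^{n-1}.$$
If $s'=s+ar$ with $|a|\le1$, Taylor's formula gives
$$(L_{s',r}\xi)_l=\sum_{j=l}^{n-1}\frac{a^{j-l}}{(j-l)!}(L_{s,r}\xi)_j+O(r^n|\xi|).\tag{2.1}$$
Together with the determinant condition, this yields
$$r^{n-1}|\xi|\lesssim|L_{s,r}\xi|\sim|L_{s',r}\xi|.\tag{2.2}$$

Fix integers $M>(n+1)^2$ and $K\ge4$. Let $\rho=K^{-\nu}$ with $\nu\in\{1,\dots,M\}$, and let $1\le H\le K^{2M}$. Partition $[0,1]$ into intervals $I$ of length $\rho$, choose $s_I\in I$, and set
$$L_I=L_{s_I,\rho},\qquad\mathcal B_I=\{\xi:|L_I\xi|_\infty\le H\}.$$

We cut all the planks $\mathcal B_I$ in the same way. For $\omega=(\omega_0,\dots,\omega_{n-1})\in[-H,H]^n$ put
$$z_0=\max\{|\omega_0|,1\},\qquad z_j=\max\{|\omega_j|,\rho^n\}\quad(j\ge1),$$
$$Q_\omega=\{y:|y_j-\omega_j|\le K^{-n}z_j\text{ for all }j\}.$$
A Whitney decomposition in each coordinate gives a set of $\lessapprox1$ points $\omega$, which we call *profiles*. It also gives real bump functions $\phi_\omega$, supported in and adapted to $Q_\omega$, with $\sum_\omega\phi_\omega=1$ on $[-H,H]^n$.

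Fix $w$ with $\int w=1$, $w(x)\sim(1+|x|)^{-n-1}$ and $\operatorname{supp}\widehat w\subset[-1,1]^n$. For a given profile, which we usually omit from the notation, define
$$\widehat{P_Ig}(\xi)=\phi_\omega(L_I\xi)\widehat g(\xi),\qquad(S_I\xi)_j=K^nz_j^{-1}(L_I\xi)_j,\qquad w_I(x)=\frac{w(S_I^{-T}x)}{|\det S_I|},$$
$$h(r)=\max_{0\le j<n}(r/\rho)^jz_j,\qquad\Lambda=h(1)\ge1.$$
For $\rho\le r\le1$ we have
$$|S_I\xi|_\infty\le1\ \Rightarrow\ |L_{s_I,r}\xi|_\infty\le K^{-n}h(r),\qquad L_I\xi\in Q_\omega\ \Rightarrow\ |L_{s_I,r}\xi|_\infty\le2h(r).\tag{2.3}$$
In both cases $|\xi|\lesssim\Lambda$. Also $h(\rho)\le H$, so $\operatorname{supp}\widehat{w_I}\subset\mathcal B_I$.

Given $\beta\in[0,1]$, write
$$\langle g\rangle=\sup_{x,\ 0<r\le1}r^{\beta-n}\int_{B(x,r)}|g|.$$
The first lemma is the locally constant property. Its scale $1/\Lambda$ depends on the profile.

**Lemma 2.1.** *(i) If $m=\mu*w_I$ with $\mu\ge0$, then $m(x+y)\lesssim(1+|S_I^{-T}y|)^{n+1}m(x)$. In particular $m(x+y)\sim m(x)$ for $|y|\lesssim1/\Lambda$.*

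*(ii) $|P_Ig|+\Lambda^{-1}|\nabla P_Ig|\lesssim|g|*w_I$. If $\operatorname{supp}\widehat F\subset L_I^{-1}Q_\omega$, then $|F|^2\lesssim|F|^2*w_I$.*

*(iii) $\|\,|g|*w_I\|_\infty\lesssim\Lambda^\beta\langle g\rangle$.*

**Proof.** Part (i) follows from the size of $w$ and from $\|S_I^{-1}\|\lesssim\Lambda$.

In the variable $S_I\xi$, the symbols of $P_I$ and $\Lambda^{-1}\nabla P_I$ are normalized bumps on a cube of side $2$. Hence their kernels are $O(w_I)$. For the second claim in (ii), use a bump equal to $1$ on $Q_\omega$ and Cauchy–Schwarz.

By (i), $|g|*w_I$ is comparable to its average over a ball of radius $1/\Lambda$. This gives (iii). $\square$

The next lemma is proved in the Appendix.

**Lemma 2.2.** *Let $u\ge2$, $q=2u-2$ and $0\le b\le1$, and fix a profile. For $I$ in any subfamily of the partition, let $F_I\in L^q$ have Fourier support in $L_I^{-1}Q_\omega$, and let $m_I=\mu_I*w_I$ with $\mu_I\ge0$, $\mu_I\not\equiv0$. Then*
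$$\int\Big|\sum_IF_I\Big|^q\Big(\sum_Im_I\Big)^{2-u}\lessapprox\Big(\frac H\Lambda\Big)^b\rho^{-\max\{u-1,(n-1)b\}}\sum_I\int|F_I|^qm_I^{2-u}.$$

We will combine it with Hölder's inequality through the identity
$$|F|^u=\big(|F|^qm^{2-u}\big)^{u/q}\big(m^u\big)^{1-u/q},\qquad \tfrac12<\tfrac uq\le1.\tag{2.4}$$
Intervals whose functions vanish identically are always discarded.

Finally we decompose the averages. Suppose that on $[0,1]$
$$\|\gamma'\|_{C^k}\le C_k\quad(k\ge0),\qquad|\det(\gamma',\dots,\gamma^{(n)})|\ge C_0^{-1},\tag{2.5}$$
and put $V=2+\sup|\gamma|$. These hypotheses allow $V$ to be arbitrarily large. Fix $0\le\chi\in C_c^\infty((0,1))$ and let
$$A_tf(x)=\int f(x-t\gamma(s))\chi(s)\,ds.$$
Let $\Delta_\lambda$, $\lambda\in2^{\mathbb Z}$, be Littlewood–Paley projections with real symbols $\psi(\xi/\lambda)$. The following lemma is also proved in the Appendix.

**Lemma 2.3.** *Let $\lambda\ge\lambda_0$, where $\lambda_0$ is large depending on $M$ and the $C_k$. Put $K=\lceil\lambda^{1/M}\rceil$ and $R=K^{n+1}$. For $t\in[1,2]$,*
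$$A_t\Delta_\lambda f(x)=\mathcal R_tf(x)+\sum_\rho\rho\int_0^1\sum_{|I|=\rho}\Pi_If(x-t\gamma(s_I))\,d\sigma,\qquad s_I=\min I+\sigma\rho .$$
*Here $\rho=K^{-\nu}$, $1\le\nu\le M$, takes only values $\rho\lessapprox\lambda^{-1/n}$. The $\Pi_I$ are real Fourier multipliers, depending on $\rho,\sigma$ but not on $t$, and the following hold.*

*(a) On the support of the symbol of $\Pi_I$, $\rho^j|\gamma^{(j)}(s_I)\cdot\xi|\le R$ for $1\le j\le n$.*

*(b) The kernel of $\Pi_I$ has $L^1$ norm $O(1)$.*

*(c) For fixed $\rho,\sigma$, each $\xi$ lies in $\lessapprox1$ of these supports.*

*(d) The kernel of $\mathcal R_t$ is $O\big(\lambda^{-1}(1+|x-t\gamma(0)|)^{-n-1}\big)$.*

## 3. The case when $\gamma$ is nondegenerate: Proof of Theorem 1.1

Assume (2.5). Let $E\subset[1,2]$ be finite, and let $\beta\in[0,1]$ be any number such that
$$N(E,\delta)\le C_E\delta^{-\beta},\qquad0<\delta\le1.\tag{3.1}$$
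Fix $\rho,\sigma$ in Lemma 2.3, write $v_I=\gamma(s_I)$, and put
$$Tf(x)=\sup_{t\in E}\Big|\sum_I\Pi_If(x-tv_I)\Big|.$$
The sufficiency in Theorem 1.1 follows from two lemmas. In both, $\epsilon>0$ depends only on $n,p,\beta$.

**Lemma 3.1.** *If $2\le p<\infty$ and $p>n\beta$, then $\|Tf\|_p\lessapprox V^{\beta/p}\rho^{\epsilon-1}\|f\|_p$.*

**Lemma 3.2.** *If $\max\{1+\beta,n\beta\}<p<2$, then $\|Tf\|_{p,\infty}\lessapprox V^{\beta/p}\rho^{\epsilon-1}\|f\|_p$.*

We first deduce the theorem. Let $\max\{1+\beta,n\beta\}<p<\infty$. We claim that for some $\epsilon'>0$,
$$\Big\|\sup_{t\in E}|A_t\Delta_\lambda f|\Big\|_p\lesssim V^{\beta/p}\min\{1,\lambda^{-\epsilon'}\}\|f\|_p,\qquad\lambda\in2^{\mathbb Z}.\tag{3.2}$$

Consider kernels bounded by $\theta^n(1+\theta|x-t\gamma(0)|)^{-n-1}$ with $0<\theta\le1$. This majorant is essentially constant on $t$-intervals of length $1/V$, and $O(V^\beta)$ such intervals cover $E$. So the associated maximal operator has norm $O(V^{\beta/p})$. This handles $\mathcal R_t$, and also $A_t\Delta_\lambda$ for $\lambda\le\lambda_0$.

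By Marcinkiewicz interpolation, Lemma 3.2 holds with the strong norm, after decreasing $\epsilon$. Hence the remaining terms of Lemma 2.3 have norm $\lessapprox V^{\beta/p}\lambda^{-\epsilon/n}$. Since $K\sim\lambda^{1/M}$, a large choice of $M$ gives (3.2).

Next let $E\subset(0,\infty)$, and suppose that every $E_k$ satisfies (3.1) with the same $C_E$. We claim that
$$\Big\|\sup_{t\in E}A_t|f|\Big\|_p\lesssim V^{\beta/p}(\log V)^2\|f\|_p.\tag{3.3}$$
By monotone convergence we may assume that $E$ is finite. Then the best constant $\mathcal A$ in this inequality is finite. Put
$$\mathcal M_{k,j}f=\sup_{t\in2^kE_k}|A_t\Delta_{2^{j-k}}f|,\qquad\alpha_j=V^{\beta/p}\min\{1,2^{-j\epsilon'}\}.$$
By (3.2) and scaling, $\|\mathcal M_{k,j}\|_{p\to p}\lesssim\alpha_j$. For $t\sim2^k$, the contribution of the frequencies below $2^{-k}/V$ is dominated by the Hardy–Littlewood maximal function $M_{HL}f$. Thus
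$$\sup_{t\in E}|A_tf|\lesssim M_{HL}f+\sum_{2^j\ge1/V}\sup_k\mathcal M_{k,j}f.$$

If $p\ge2$, we bound the supremum in $k$ by the $\ell^p$ norm. The Littlewood–Paley inequality gives $\|\sup_k\mathcal M_{k,j}f\|_p\lesssim\alpha_j\|f\|_p$, and (3.3) follows.

If $p<2$, we use the bootstrap of Nagel–Stein–Wainger [15]. The map $(f_k)\mapsto(\mathcal M_{k,j}f_k)$ has norm $O(\alpha_j)$ on $L^p(\ell^p)$. It has norm $O(\mathcal A)$ on $L^p(\ell^\infty)$, because $A_t$ is positive and $|\Delta_\lambda f_k|\lesssim M_{HL}(\sup_l|f_l|)$. By linearization and interpolation, its norm on $L^p(\ell^2)$ is $O(\alpha_j^{p/2}\mathcal A^{1-p/2})$. Apply this to $f_k=\widetilde\Delta_{2^{j-k}}f$, where $\widetilde\Delta_\lambda$ is a wider projection with $\Delta_\lambda\widetilde\Delta_\lambda=\Delta_\lambda$. The Littlewood–Paley inequality gives
$$\mathcal A\lesssim1+\mathcal A^{1-p/2}\,V^{\beta/2}\log V,$$
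which proves (3.3).

For an arbitrary $E$, the sets $E_k$ satisfy (3.1) uniformly with any exponent larger than $\beta(E)$, and always with exponent $1$. A nondegenerate curve remains nondegenerate on a slightly larger interval, so after a reparametrization (3.3) bounds $\mathcal M^E_\gamma$. This proves the sufficiency in Theorem 1.1. The necessity is proved in Section 4.

To prove the two lemmas, we apply Section 2 with $e=\gamma'$ and $H=R/\rho$. By Lemma 2.3(a), the symbol of $\Pi_I$ is supported in $\mathcal B_I$. The constant in Lemma 2.2 is then
$$\lessapprox\Lambda^{-b}\rho^{-\kappa(u,b)},\qquad\kappa(u,b):=\max\{u-1+b,\;nb\}.\tag{3.4}$$

### 3.1 Proof of Lemma 3.1

Lemma 2.3(b),(c) and interpolation between $p=2$ and $p=\infty$ give
$$\sum_I\|\Pi_If\|_p^p\lessapprox\|f\|_p^p.\tag{3.5}$$
If $\beta<1$ and $p>n\beta$, then $\kappa(p,\beta)<p$. So in this case the lemma follows from the next estimate.

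**Proposition 3.3.** *If $p\ge2$ and $\operatorname{supp}\widehat{g_I}\subset\mathcal B_I$, then*
$$\int\sup_{t\in E}\Big|\sum_Ig_I(x-tv_I)\Big|^pdx\lessapprox V^\beta\rho^{-\kappa(p,\beta)}\sum_I\|g_I\|_p^p.$$

**Proof.** Let $\mathcal N<\infty$ be the best constant in this inequality, and normalize $\sum\|g_I\|_p^p=1$. Put $q=2p-2$ and $\kappa=\kappa(p,\beta)$. Fix a profile and set
$$m_I=|g_I|*w_I,\qquad F(x,t)=\sum_IP_Ig_I(x-tv_I),\qquad m(x,t)=\sum_Im_I(x-tv_I).$$
Since $\widehat{m_I}$ is supported in $\mathcal B_I$ and $\|m_I\|_p\le\|g_I\|_p$, the definition of $\mathcal N$ gives
$$\int\sup_{t\in E}m^p\,dx\le\mathcal N.\tag{3.6}$$

Cover $E$ by $O((V\Lambda)^\beta)$ intervals $\tau$ of length $\ell=(V\Lambda)^{-1}$. By Lemma 2.1(i), $m(x,t)\sim m(x,t')$ for $t,t'\in\tau$. The fundamental theorem of calculus therefore gives
$$\sup_{t\in\tau}|F|^qm^{2-p}\lesssim\frac1\ell\int_\tau\big(|F|^q+|\ell\,\partial_tF|^q\big)m^{2-p}\,dt.\tag{3.7}$$
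For fixed $t$, both $F$ and $\ell\,\partial_tF$ are sums of functions with Fourier supports in the sets $L_I^{-1}Q_\omega$. By Lemma 2.1(ii), the $I$-th summand is $O(m_I(x-tv_I))$. Apply Lemma 2.2 with $u=p$ and $b=\beta$, and note that $q+2-p=p$. Summing over $\tau$, we obtain
$$\int\sup_{t\in E}|F|^qm^{2-p}\,dx\lessapprox(V\Lambda)^\beta\cdot\Lambda^{-\beta}\rho^{-\kappa}\sum_I\|m_I\|_p^p\le V^\beta\rho^{-\kappa}.\tag{3.8}$$

By (2.4), (3.6) and (3.8),
$$\int\sup_{t\in E}|F|^p\,dx\lessapprox(V^\beta\rho^{-\kappa})^{p/q}\mathcal N^{1-p/q}.$$
Each $g_I$ is the sum of $P_Ig_I$ over $\lessapprox1$ profiles. Hence $\mathcal N\lessapprox(V^\beta\rho^{-\kappa})^{p/q}\mathcal N^{1-p/q}$, which proves the proposition. $\square$

It remains to treat $\beta=1$ and $p>n$. We apply Section 2 in $\mathbb R^{n+1}$, with $e(s)=(\gamma(s)-\gamma(0),1)$ and $H=R$. We claim that if $g_I\in L^p(\mathbb R^{n+1})$ have Fourier supports in the corresponding planks, then
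$$\int_{\mathbb R^n}\sup_{t\in\mathbb R}\Big|\sum_Ig_I(x-t\gamma(0),t)\Big|^pdx\lessapprox V\rho^{-\max\{p-1,n\}}\sum_I\|g_I\|_p^p.\tag{3.9}$$
The best constant is finite, by Sobolev embedding in $t$ and Bernstein's inequality.

Normalize as before, and define $F$ and $m$ by evaluating $\sum P_Ig_I$ and $\sum|g_I|*w_I$ at $(x-t\gamma(0),t)$. Then the analogue of (3.6) holds, and so does (3.7). Sum (3.7) over a partition of $\mathbb R$ into intervals of length $(V\Lambda)^{-1}$, and apply Lemma 2.2 in $\mathbb R^{n+1}$ with $b=1$. This gives
$$\int\sup_{t\in\mathbb R}|F|^qm^{2-p}\,dx\lessapprox V\Lambda\cdot\frac R\Lambda\,\rho^{-\max\{p-1,n\}}.$$
Now (3.9) follows from (2.4), exactly as above.

Choose a Schwartz function $\zeta$ with $|\zeta|\ge1$ on $[1,2]$ and $\operatorname{supp}\widehat\zeta\subset[-1,1]$. Put
$$g_I(x,t)=\zeta(t)\,\Pi_If\big(x-t(v_I-\gamma(0))\big).$$
On its Fourier support, $|e(s_I)\cdot(\xi,\xi_{n+1})|\le1$. Lemma 2.3(a) gives the other conditions defining the plank. Since $\max\{p-1,n\}<p$, estimates (3.9) and (3.5) finish the proof of Lemma 3.1. $\square$

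### 3.2 Proof of Lemma 3.2

Put
$$u=p'>2,\qquad q=2u-2,\qquad b=\beta(u-1),\qquad\kappa=\kappa(u,b).$$
The condition $p>1+\beta$ says that $b<1$, and $p>n\beta$ says that $nb<u$. Therefore
$$\kappa<u.\tag{3.10}$$
We need a counterpart of Proposition 3.3.

**Proposition 3.4.** *If $g_I\in L^1$, $\operatorname{supp}\widehat{g_I}\subset\mathcal B_I$ and $\langle g_I\rangle\le\Gamma$ for all $I$, then*
$$\int\Big|\sum_Ig_I\Big|^u\lessapprox\Gamma^{u-1}\rho^{-\kappa}\sum_I\|g_I\|_1.$$

**Proof.** By homogeneity we may take $\Gamma=1$. Let $\mathcal K$ be the best constant. It is finite, since the $g_I$ are bounded by Lemma 2.1(ii),(iii).

Fix a profile, and put $F=\sum P_Ig_I$, $m_I=|g_I|*w_I$ and $m=\sum m_I$. The functions $m_I$ satisfy the same hypotheses as the $g_I$, so
$$\int m^u\le\mathcal K\sum_I\|g_I\|_1.$$
By Lemma 2.1(iii), $m_I^{u-1}\lesssim\Lambda^{b}$. Lemma 2.2 and (3.4) give
$$\int|F|^qm^{2-u}\lessapprox\Lambda^{-b}\rho^{-\kappa}\sum_I\int m_I^u\lesssim\rho^{-\kappa}\sum_I\|g_I\|_1.$$
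Use (2.4) and sum over the profiles. We get $\mathcal K\lessapprox\rho^{-\kappa u/q}\mathcal K^{1-u/q}$, as required. $\square$

Let $Y\subset\mathbb R^n$ have finite measure. Linearizing the supremum, we find disjoint sets $X_t$, $t\in E$, and a function $g$ with $|g|\le1_Y$, such that
$$\int_YTf=\int f\sum_I\Pi_I\mu_I\ \text{(up to complex conjugation)},\qquad\mu_I(x)=\sum_{t\in E}(g1_{X_t})(x+tv_I).$$
By (3.10), it suffices to prove that
$$\int\Big|\sum_I\Pi_I\mu_I\Big|^u\lessapprox V^{\beta(u-1)}\rho^{-\kappa}|Y|.\tag{3.11}$$
Fix a profile and put $G_I=P_I\Pi_I\mu_I$, $G=\sum G_I$. It is enough to prove (3.11) for $G$. We use the covering of $E$ twice.

First, let $0<r\le1$. As $t$ runs over an interval of length $r/V$, the balls $B(x+tv_I,r)$ stay in one ball of radius $2r$. Since the $X_t$ are disjoint,
$$\int_{B(x,r)}|\mu_I|\le\sum_{t\in E}|X_t\cap B(x+tv_I,r)|\lesssim N(E,r/V)\,r^n\lesssim V^\beta r^{n-\beta}.$$
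Convolution with an $L^1$-bounded kernel preserves this bound. By Lemma 2.3(b) and Lemma 2.1(ii),(iii),
$$\langle G_I\rangle\lesssim V^\beta,\qquad\|G_I\|_\infty\lesssim(V\Lambda)^\beta.\tag{3.12}$$

Second, given $f_I\in L^2$, put $F(x,t)=\sum_IP_I\Pi_If_I(x-tv_I)$. By Plancherel's theorem and Lemma 2.3(c),
$$\|F(\cdot,t)\|_2^2+(V\Lambda)^{-2}\|\partial_tF(\cdot,t)\|_2^2\lessapprox\sum_I\|f_I\|_2^2.$$
Covering $E$ by intervals of length $(V\Lambda)^{-1}$ gives $\|\sup_{t\in E}|F|\|_2^2\lessapprox(V\Lambda)^\beta\sum\|f_I\|_2^2$. By duality,
$$Z:=\sum_I\|G_I\|_2^2\lessapprox(V\Lambda)^\beta|Y|.\tag{3.13}$$

Now choose the weights $m_I=|G_I|^2*w_I$ and $m=\sum m_I$. Then $\sum\|m_I\|_1=Z$, and $\langle m_I\rangle\lesssim(V^2\Lambda)^\beta$ by (3.12). Proposition 3.4 gives
$$\int m^u\lessapprox(V^2\Lambda)^b\rho^{-\kappa}Z.$$
By Lemma 2.1(ii), $|G_I|^qm_I^{2-u}\lesssim|G_I|^2$. So Lemma 2.2 gives
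$$\int|G|^qm^{2-u}\lessapprox\Lambda^{-b}\rho^{-\kappa}Z.$$
We have $1-u/q=(u-2)/q$ and $2b/q=\beta$. Hence (2.4) and (3.13) yield
$$\int|G|^u\lessapprox\Lambda^{-bu/q}(V^2\Lambda)^{b(u-2)/q}\rho^{-\kappa}Z=\Lambda^{-\beta}V^{\beta(u-2)}\rho^{-\kappa}Z\lessapprox V^{\beta(u-1)}\rho^{-\kappa}|Y|.$$
This proves (3.11) and the lemma. $\square$

## 4. Counterexamples

The following theorem contains the negative parts of Theorems 1.1 and 1.3.

**Theorem 4.1.** *Let $\gamma$ be of finite type and $d=d(\gamma)$. Then $d\ge n$, with equality if $\gamma$ is nondegenerate. If $\mathcal M^E_\gamma$ is bounded on $L^p$, $1\le p<\infty$, then $p\ge d\beta(E)$ and $p\ge1+\beta(E)$.*

**Proof.** There is an open interval on which $\gamma$ is nondegenerate; this follows, for instance, from the rescaling in Section 5. Suppose that $\gamma\in\operatorname{span}\{\gamma',\dots,\gamma^{(l)}\}$ throughout this interval for some $l\le n-1$, and take $l$ minimal. Then $l\ge1$, and $\gamma=\sum_{i=1}^l c_i\gamma^{(i)}$ with smooth $c_i$. Differentiating and comparing the coefficients of $\gamma^{(l+1)}$ gives $c_l=0$, a contradiction.

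So at some point $s_1$ the vectors $\gamma,\gamma',\dots,\gamma^{(n-1)}$ are independent. Choose $\xi$ with $\xi\cdot\gamma(s_1)=1$ and $\xi\cdot\gamma^{(j)}(s_1)=0$ for $1\le j<n$. This shows that $d\ge n$. For a nondegenerate curve, $d\le n$ is immediate.

By scaling, the operators $\mathcal M_\gamma^{E_k}$ are bounded uniformly in $k$. In the two tests below, indicator functions may be replaced by continuous majorants.

Choose $\xi,s_0$ with $\xi\cdot\gamma(s)-1=O(|s-s_0|^d)$. Let $f$ be the indicator of $\{|x|\le C,\ |\xi\cdot x|\le C\delta\}$, with $C$ large. If $|x|\le C/2$ and $|\xi\cdot x-t|\le\delta$ for some $t\in E_k$, then $\mathcal M^{E_k}_\gamma f(x)\gtrsim\delta^{1/d}$. These points form a set of measure $\gtrsim\delta N(E_k,\delta)$. Therefore $N(E_k,\delta)\lesssim\delta^{-p/d}$, and $p\ge d\beta(E)$.

Next let $f$ be the indicator of $B(0,C\delta)$. Since $\gamma(s_1)$ and $\gamma'(s_1)$ are independent, the map $(t,s)\mapsto t\gamma(s)$ is bi-Lipschitz on $[1,2]\times J$ for a short interval $J$ containing $s_1$. The $\delta$-neighborhood of $\bigcup_{t\in E_k}t\gamma(J)$ thus has measure $\gtrsim\delta^{n-1}N(E_k,\delta)$, and $\mathcal M_\gamma^{E_k}f\gtrsim\delta$ on it. Therefore $N(E_k,\delta)\lesssim\delta^{1-p}$, and $p\ge1+\beta(E)$. $\square$

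## 5. The case when $\gamma$ is of finite type: Proof of Theorem 1.3

We decompose dyadically around a point and rescale, as in [11, 17, 14]. Let $\max\{1+\beta(E),d\beta(E)\}<p<\infty$. Choose $\beta\in[0,1]$ such that all $E_k$ satisfy (3.1) uniformly and $p>\max\{1+\beta,d\beta\}$. Then $p>n\beta$ as well. By compactness, it suffices to treat a small neighborhood of each $s_0\in[0,1]$.

Let $a_1<\dots<a_n$ be the values of $j$ at which the span of $\gamma'(s_0),\dots,\gamma^{(j)}(s_0)$ increases. A linear change of coordinates commutes with dilations and preserves the operator norm. In the basis $\gamma^{(a_i)}(s_0)/a_i!$, we have
$$\gamma(s_0+s)=\big(c_i+s^{a_i}\varphi_i(s)\big)_{i=1}^n,\qquad\varphi_i(0)=1,$$
with smooth $\varphi_i$. If $c_i\ne0$, then $\gamma_i/c_i-1$ vanishes to order $a_i$ at $s_0$. Hence $a_i\le d$ whenever $c_i\neq0$.

For $\varepsilon=\pm2^{-k}$, substitute $s=\varepsilon(1+3\sigma)$ and divide the $i$-th coordinate by $\varepsilon^{a_i}$. We obtain the curves
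$$\gamma_\varepsilon(\sigma)=\Big(\varepsilon^{-a_i}c_i+(1+3\sigma)^{a_i}\varphi_i\big(\varepsilon(1+3\sigma)\big)\Big)_{i=1}^n,\qquad0\le\sigma\le1.$$
As $\varepsilon\to0$, $\gamma_\varepsilon'$ converges in $C^\infty$ to the derivative of $((1+3\sigma)^{a_i})_{i=1}^n$. This curve is nondegenerate, by Vandermonde's determinant. So for $k\ge k_0$ the curves $\gamma_\varepsilon$ satisfy (2.5) uniformly, with $V\lesssim2^{kd}$.

Take $\chi=1$ on $[1/6,2/3]$. The corresponding $s$-intervals cover a punctured neighborhood of $0$. By (3.3), this neighborhood contributes at most
$$C\sum_{k\ge k_0}2^{-k}\,2^{kd\beta/p}\,k^2$$
to the operator norm. The series converges because $p>d\beta$. Together with Theorem 4.1, this proves Theorem 1.3. $\square$

## 6. Appendix

This appendix contains the proofs of Lemmas 2.2 and 2.3. We use the decoupling theorem of Bourgain–Demeter–Guth [3]; see also [9, Theorem 1.2]. It is usually stated for $q=j(j+1)$ and $n=j$. The form below follows by the standard interpolation and Minkowski's inequality.

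**Theorem 6.1.** *Let $1\le j\le n$, $q\ge2$ and $C,\epsilon>0$. For $0\le l<K$, suppose that $\widehat{G_l}$ is supported in $\mathcal U_l\times\mathbb R^{n-j}$, where $\mathcal U_l$ is the $CK^{-j}$-neighborhood of*
$$\{(a,a^2/2!,\dots,a^j/j!):l/K\le a\le(l+1)/K\}.$$
*Then*
$$\Big\|\sum_lG_l\Big\|_q^q\lesssim_{C,\epsilon}K^{\epsilon+(q/2-j(j+1)/2)_+}\Big(\sum_l\|G_l\|_q^2\Big)^{q/2}.$$

**Proof of Lemma 2.2.** Put $r_i=K^{-i}$ for $0\le i\le\nu$. For a $K$-adic interval $J$, let $F_J=\sum_{I\subset J}F_I$ and $m_J=\sum_{I\subset J}m_I$, omitting intervals for which these sums are empty. Define
$$\mathcal E_i=\sum_{|J|=r_i}\int|F_J|^qm_J^{2-u}.$$
We must compare $\mathcal E_0$ with $\mathcal E_\nu$. Below, $J'$ runs over the children of $J$. For $x_{J'}\ge0$, Hölder's inequality gives
$$\Big(\sum_{J'}x_{J'}^2\Big)^{u-1}m_J^{2-u}\le\sum_{J'}x_{J'}^q\,m_{J'}^{2-u}.\tag{6.1}$$
Since $|F_J|^2\le K\sum|F_{J'}|^2$, we always have
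$$\mathcal E_i\le K^{u-1}\mathcal E_{i+1}.\tag{6.2}$$

Call $i$ *regular of type $j$* if $[K^{-n}r_i,K^nr_i]\subset[\rho,1]$ and $h(r)=(r/\rho)^jz_j$ throughout this interval. The maximizing index in the definition of $h$ is nondecreasing in $r$. So all but $O(n^2)$ indices $i$ are regular. We claim that for $i$ regular of type $j$,
$$\mathcal E_i\lesssim K^{1/M+(u-1-j)_+}\mathcal E_{i+1}.\tag{6.3}$$

For $j=0$ this is (6.2). Let $j\ge1$, and write $r=r_i$. Comparing the terms of $h$ at $K^{\pm n}r$ gives
$$(r/\rho)^lz_l\le K^{-n}h(r),\qquad l\ne j.$$
Also $(r/\rho)^jz_j\ge z_0\ge1$. This forces $z_j>\rho^n$, and so $z_j=|\omega_j|$. Finally, $r^{n-1}\Lambda\le h(r)$ and $r\le K^{-n}$, so $r^n\Lambda\le K^{-n}h(r)$.

Fix $J$ with $|J|=r$, and let $s_J$ be its right endpoint. For $I\subset J$ put $a_I=(s_J-s_I)/r\in[0,1]$. If $L_I\xi\in Q_\omega$, the preceding bounds and (2.1) show that
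$$\frac{\operatorname{sgn}\omega_j}{h(r)}(L_{s_J,r}\xi)_l=\frac{a_I^{j-l}}{(j-l)!}+O(K^{-n}),\qquad0\le l<j.\tag{6.4}$$
As $I$ ranges over a child $J'$, the number $a_I$ stays in one of the $K$ intervals of Theorem 6.1.

Let $U=K^nh(r)^{-1}L_{s_J,r}$. Choose a Schwartz function $\vartheta$ with $\vartheta(0)\ne0$ and $\operatorname{supp}\widehat\vartheta\subset[-1,1]^n$, and put $\vartheta_y(x)=\vartheta(U^{-T}(x-y))$. Multiplication by $\vartheta_y$ enlarges Fourier supports by a set on which $|L_{s_J,r}\xi|_\infty\le K^{-n}h(r)$, so it preserves (6.4). We may therefore apply Theorem 6.1 after a linear change of variables. Since $q/2=u-1$ and $j(j+1)/2\ge j$, we get
$$\|F_J\vartheta_y\|_q^q\lesssim K^{1/M+(u-1-j)_+}\Big(\sum_{J'}\|F_{J'}\vartheta_y\|_q^2\Big)^{u-1}.\tag{6.5}$$

By (2.2) and (2.3), $\|US_I^{-1}\|\lesssim1$ for $I\subset J$. Hence $|S_I^{-T}x|\lesssim|U^{-T}x|$. Let $m$ be $m_J$ or any $m_{J'}$. By Lemma 2.1(i), both $m(x)/m(y)$ and its reciprocal are $O((1+|U^{-T}(x-y)|)^{n+1})$. Consequently
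$$m(x)^{2-u}\sim|\det U|^{-1}\int|\vartheta_y(x)|^qm(y)^{2-u}\,dy.\tag{6.6}$$
Multiply (6.5) by $m_J(y)^{2-u}$, apply (6.1), and integrate in $y$. Using (6.6) on both sides and summing over $J$, we obtain (6.3).

Let $j_i$ be the type of a regular index $i$. Iterating (6.2) and (6.3) at most $M$ times gives
$$\mathcal E_0\lessapprox\prod_{i\text{ regular}}K^{(u-1-j_i)_+}\,\mathcal E_\nu.$$
The ratio $h(r_i)/h(r_{i+1})$ equals $K^{j_i}$ for regular $i$, and it never exceeds $K^{n-1}$. Since $h(\rho)\le H$,
$$\Lambda/H\lessapprox\prod_{i\text{ regular}}K^{j_i}.$$
For $0\le j\le n-1$ and $0\le b\le1$ we have
$$(u-1-j)_++bj\le\max\{u-1,(n-1)b\}.$$
There are at most $\nu$ regular indices and $K^\nu=\rho^{-1}$, so the lemma follows. $\square$

**Proof of Lemma 2.3.** Throughout, $|\xi|\sim\lambda$. Choose a real $\eta\in C_c^\infty((-1,1)^n)$ equal to $1$ on $[-\frac12,\frac12]^n$. Put
$$Y_j=\rho^j\gamma^{(j)}(s)\cdot\xi,\qquad\Theta_\rho(s,\xi)=\eta(Y_1/R,\dots,Y_n/R).$$
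Then $\Theta_{K^{-M}}=1$, and $\Theta_\rho=0$ unless $\rho^n\lambda\lesssim R$. Since $M>(n+1)^2$, the last condition implies that $\rho R$ is as small as we wish when $\lambda$ is large. It then also gives $|Y_j|\lesssim_j1$ for $j>n$. In particular $\Theta_1=0$, and
$$1=\sum_\rho a_\rho,\qquad a_\rho=\Theta_\rho-\Theta_{K\rho},\qquad\rho=K^{-1},\dots,K^{-M}.$$
We have $\Theta_\rho=1$ wherever $\Theta_{K\rho}\ne0$. So on the support of $a_\rho$,
$$\rho\lessapprox\lambda^{-1/n},\qquad K/2\le\max_{1\le j\le n}|Y_j|\le R.$$

Let $a_\rho^0=a_\rho\,\eta(0,Y_2,\dots,Y_n)$. On its support, $|Y_1|\ge K/2$ and $|Y_j|\lesssim_j1$ for all $j\ge2$. Since $\rho\,\partial_sY_j=Y_{j+1}$, we have $|(\rho\,\partial_s)^ka^0_\rho|\lesssim_k1$. The same bound holds for the $\xi$-derivatives of $a^0_\rho$. Thus each integration by parts in
$$\psi(\xi/\lambda)\int e^{-it(\gamma(s)-\gamma(0))\cdot\xi}\chi(s)a_\rho^0(s,\xi)\,ds$$
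gains a factor $K^{-1}\le\lambda^{-1/M}$. This function and its $\xi$-derivatives are therefore $O(\lambda^{-N})$ for every $N$. Multiplied by $e^{-it\gamma(0)\cdot\xi}$ and summed over $\rho$, these functions form the symbol of $\mathcal R_t$. This proves (d).

Let $\Pi_I$ have symbol $\chi(s_I)\psi(\xi/\lambda)(a_\rho-a^0_\rho)(s_I,\xi)$. The stated decomposition follows from
$$\int_0^1\Phi(s)\,ds=\rho\int_0^1\sum_I\Phi(s_I)\,d\sigma.$$
Part (a) is clear. Each factor in the symbol is built from fixed bump functions composed with linear maps, and these are Fourier transforms of measures of bounded mass. This gives (b).

For (c), fix $\xi$. If $\xi$ lies in the support for $I$, then at $s=s_I$ we have $\max_{i\le n}|Y_i|\le R$, and $|Y_j|\ge1/2$ for some $2\le j\le n$. By (2.5), we can divide $[0,1]$ into $O(1)$ equal intervals such that on each of them $|\gamma^{(l)}\cdot\xi|\gtrsim\lambda$ for some $1\le l\le n$. Fix one of these intervals, and count the points $s_I$ in it that correspond to a given $j$.

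We must have $j\le l$. Otherwise $\rho^j\lambda\gtrsim1$ and $\rho^l\lambda\lesssim R$ would give $\rho R\gtrsim1$. By Rolle's theorem, $Y_j$ has at most $n$ zeros in the interval. Since $\rho\,\partial_sY_{j-1}=Y_j$, the subset where $|Y_j|\ge1/4$ and $|Y_{j-1}|\le CR$ has measure $O(R\rho)$.

By (2.2), $|Y_i|\lesssim R$ for $1\le i\le n+1$ within distance $\rho$ of $s_I$. So for suitable constants $C$ and $c>0$, this subset contains every point of the interval within distance $c\rho/R$ of $s_I$. The points $s_I$ are $\rho$-separated, so there are $O(R^2)$ of them. This proves (c). $\square$
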